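\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\sos}{\mathrm{SoS}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fro}[1]{\lVert #1\rVert_F}
\newcommand{\op}[1]{\lVert #1\rVert_{\mathrm{op}}}

\title{A Short Proof of the Sum-of-Squares Lower Bound\\ for Sparse Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jones, Potechin, Rajendran, Tulsiani and Xu proved that, for
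$\log^2 n\le d\le\sqrt n$, the degree-$D$ Sum-of-Squares relaxation of
independent set on $G_{n,d/n}$ has value at least
$n/(D^{O(1)}\sqrt d\log n)$. We give a short and elementary proof of a
stronger statement: the value is $\Omega(n/\sqrt d)$ for every $D$ up to
$\Omega(n/(d\log d))$.

We build the graph and a pseudocalibrated moment matrix together, one random
pair of vertices at a time, and follow the Frobenius distance from this matrix
to the positive semidefinite cone. One inequality of linear algebra shows that
the distance grows slowly. The proof uses no graph matrices, trace method or
approximate factorization, and the only external probabilistic estimate it
needs is McDiarmid's inequality. It also recovers the planted clique lower
bound of Barak et al.
\end{abstract}

\section{Introduction}

The Sum-of-Squares (SoS) hierarchy is a sequence of semidefinite relaxations,
indexed by a degree $D$, whose strength and size increase with $D$. Lower
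bounds against it are a main source of evidence that an average-case problem is
hard. A basic example is the task of certifying an upper bound on the
independence number of the Erd\H{o}s--R\'enyi graph $G_{n,d/n}$. For large $d$
the independence number is about $2n\ln d/d$ \cite{Frieze90}, while the
degree-$2$ relaxation, the Lov\'asz $\vartheta$ function, has value
$\Theta(n/\sqrt d)$ \cite{CO05}.

Jones, Potechin, Rajendran, Tulsiani and Xu \cite{JPRTX} showed that most of
this gap survives at higher degree. Their proof, like the planted clique lower
bound \cite{BHKKMP} that it extends, expands a candidate moment matrix into
graph matrices and controls the terms through a recursive factorization. In
this paper we prove their theorem, with better parameters, without expanding
the moment matrix at all.

\subsection{Our main results}

\begin{definition}[Pseudoexpectation]
A linear functional $\pE$ on the real polynomials of degree at most $D$ in
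$x_1,\dots,x_n$ is a \emph{degree-$D$ pseudoexpectation} if $\pE[1]=1$ and
$\pE[f^2]\ge0$ whenever $\deg f\le D/2$. It is \emph{feasible} for a graph $G$
on $[n]$ if $\pE[fg]=0$ whenever $\deg(fg)\le D$ and $g$ is one of the
constraint polynomials
\[
x_v^2-x_v\quad(v\in[n]),\qquad\qquad x_ux_v\quad(\{u,v\}\in E(G)).
\]
Its \emph{objective value} is $\sum_v\pE[x_v]$. For $D\ge2$, we write
$\sos_D(G)$ for the supremum of the objective value over feasible degree-$D$
pseudoexpectations.
\end{definition}

Throughout, ``w.h.p.''\ means with probability $1-O(n^{-a})$ for some $a>0$.
Here is the main theorem of \cite{JPRTX}.

\begin{theorem}[\cite{JPRTX}]\label{thm:jprtx}
The following holds for some absolute constant $c_0$ and all large $n$. Suppose
that $(\log n)^2\le d\le\sqrt n$ and
\[
k\le\frac{n}{D^{c_0}\,\sqrt d\,\log n}.
\]
Then w.h.p.\ $G\sim G_{n,d/n}$ has a feasible degree-$D$ pseudoexpectation with
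objective value at least $(1-o(1))k$.
\end{theorem}

We obtain it, with $c_0=2$, from the following result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, whenever $2\le d\le n/2$ and
$2\le D\le\frac{cn}{d\ln d}$, the graph $G\sim G_{n,d/n}$ satisfies
\[
\Pr\left[\sos_D(G)>\frac{cn}{\sqrt d}\right]\ge1-e^{-cn/d}.
\]
\end{theorem}

\begin{remark}
For large $d$, the value is optimal up to a constant factor, by the bound on
$\vartheta$ above. The degree is optimal up to a factor $O(\ln^2d)$, because
the hierarchy is exact once $D$ is twice the independence number
\cite{Laurent03}. For constant $d$ the theorem gives a lower bound at degree
$\Omega(n)$. Removing the factor $\log n$ and improving the dependence on $D$
were both posed as open problems in \cite{JPRTX}.
\end{remark}

The same lemmas give the companion theorem of \cite{JPRTX} for denser graphs.
The case $d=n/2$ is the planted clique lower bound of \cite{BHKKMP}.

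\begin{theorem}[\cite{JPRTX}]\label{thm:dense}
Given $\eps_1,\eps_2>0$, there exists $\delta>0$ with the following property.
If $n^{\eps_1}\le d\le n/2$ and $k\le n/d^{1/2+\eps_2}$, then w.h.p.\
$G\sim G_{n,d/n}$ has a feasible pseudoexpectation of degree
$\lfloor\delta\log d\rfloor$ with objective value at least $k$.
\end{theorem}

\subsection{Our approach}

Our candidate solution is a randomized form of ordinary pseudocalibration,
truncated by the number of vertices. We depart from \cite{JPRTX} in two ways.

First, we do not prove that its moment matrix is positive semidefinite (PSD).
We prove only that it is very close to a PSD matrix, and then correct it. The
distance to the PSD cone can be followed while the graph is being generated,
and this replaces both the norm bounds and the factorization.

Second, we do not need the candidate to succeed on most graphs. The quantity
$\sos_D(G)$ is so concentrated that success with exponentially small
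probability is enough. For this reason we need neither a quiet planted
distribution nor the connected truncation of \cite{JPRTX}.

\subsection{Related work}

Pseudocalibration, including the truncation by number of vertices, is due to
Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHKKMP}. Their
positivity argument was made into a general method by Potechin and Rajendran
\cite{PR20}, and Pang \cite{Pang21} extended their lower bound to include an
exact size constraint. The closest work after \cite{JPRTX} is by Kothari,
Potechin and Xu \cite{KPX24}. They prove a lower bound of
$\Omega(n/(D^4\sqrt d))$ for constant $d$, using sharper norm bounds for graph
matrices. At degree $2$, Potechin and Xu \cite{PX26} recently showed that
$\vartheta(G_{n,1/2})=(1+o(1))\sqrt n$, again using graph matrices. We know of
no earlier proof of Theorem~\ref{thm:jprtx} that avoids graph matrices and the
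approximate factorization.

Several of our ingredients are borrowed. Concentration by vertex exposure goes
back to Shamir and Spencer \cite{SS87}. Using it to amplify an exponentially
weak second moment bound is Frieze's idea \cite{Frieze90}. Correcting a nearly
feasible semidefinite solution by mixing in a true distribution is standard;
see, for example, \cite{RS09}. The Frobenius norm of the positive part of a
matrix appears in the duality argument of Hopkins et al.\ \cite{HKPRSS17}.
Following a potential along a martingale of reweighted measures is in the
spirit of Eldan's stochastic localization \cite{Eldan13}. To our knowledge, the
new step is Lemma~\ref{lem:step} and its application to the moment matrix.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} outlines
the argument. Section~\ref{sec:construction} constructs the candidate solution.
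Section~\ref{sec:psd} proves Theorems~\ref{thm:main} and~\ref{thm:jprtx}, and
Section~\ref{sec:dense} proves Theorem~\ref{thm:dense}.

\section{Technical Preliminaries}\label{sec:prelim}

\subsection{Moment matrices and the PSD cone}

For $S\subseteq[n]$, let $x^S=\prod_{v\in S}x_v$ and let $\one_S$ be the
indicator vector of $S$.

\begin{definition}[Moment matrix]
The moment matrix of a function $m:2^{[n]}\to\mathbb R$ has rows and columns
indexed by \emph{all} subsets of $[n]$, and entries
$\Lambda[S,S']=m(S\cup S')$.
\end{definition}

By the spectral theorem, a real symmetric matrix can be written uniquely as
$M=M_+-M_-$ with $M_+,M_-\succeq0$ and $M_+M_-=0$. Our potential function is
\begin{equation}\label{eq:phi}
\Phi(M):=\fro{M_-}^2=\min_{Y\succeq0}\fro{M-Y}^2 .
\end{equation}
For the second equality, work in an eigenbasis of $M$ and use that the diagonal
entries of $Y$ are nonnegative. Note that $M\succeq-\sqrt{\Phi(M)}\,I$.

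\subsection{Concentration of the SoS value}

\begin{fact}[McDiarmid \cite{McD89}]\label{fact:mcd}
Let $Z$ be a function of $n$ independent random variables that changes by at
most $1$ when any one of them is changed. For every $u\ge0$, both
$\Pr[Z\ge\E Z+u]$ and $\Pr[Z\le\E Z-u]$ are at most $e^{-2u^2/n}$.
\end{fact}

\begin{lemma}\label{lem:concentration}
For $D\ge2$ and $G\sim G_{n,p}$, the random variable $Z=\sos_D(G)$ satisfies
the tail bounds of Fact~\ref{fact:mcd}.
\end{lemma}

\begin{proof}
Suppose that $G$ and $G'$ differ only in edges at a vertex $v$, and that $\pE$
is feasible for $G$. Then $f\mapsto\pE[f|_{x_v=0}]$ is a pseudoexpectation that
is feasible for $G'$. Its objective value is smaller by
$\pE[x_v]=1-\pE[(1-x_v)^2]\le1$. Hence $|\sos_D(G)-\sos_D(G')|\le1$. Apply
Fact~\ref{fact:mcd}, taking the $v$th variable to be the set of edges from $v$
to $\{1,\dots,v-1\}$.
\end{proof}

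\section{An overview of the proof techniques}\label{sec:overview}

Let $p=d/n$, and let $k$ be the objective value we aim for.

\paragraph{Generating the solution with the graph.}
Start with the moments of a random set that contains each vertex with
probability $k/n$, and replace all moments of degree above a threshold $T$ by
zero. Now repeat the following step $\Theta(pn^2)$ times. Pick a random pair
$\{u,v\}$ and toss a coin. On heads, reweight by $1+x_ux_v$. On tails, reweight
by $1-x_ux_v$ and make $\{u,v\}$ an edge. The moments form a martingale, and
they satisfy the edge constraints exactly.

\paragraph{Following the distance to the PSD cone.}
At the start, $\Phi$ is at most $e^{-\Omega(T)}$, provided that $T$ is a large
multiple of $k^2/n$. A single step can multiply $\Phi$ by a constant, but on
average it does much less. The first-order change cancels between heads and
tails. The second-order change involves only those rows of the negative part
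whose index contains both $u$ and $v$. Nonzero rows are indexed by sets of size
at most $T$, and such a set contains a random pair with probability at most
$(T/n)^2$. So the whole process multiplies $\E\Phi$ by only $e^{O(pT^2)}$. The
matrix therefore remains exponentially close to PSD as long as
\[
k^2/n\ll T\ll1/p .
\]
Such a $T$ exists precisely when $k\ll n/\sqrt d$.

\paragraph{Normalizing.}
The total mass of the solution has mean $1$ but need not be concentrated. Its
second moment is at most about $e^{k^2/n}$. A deviation of $\sos_D(G)$ by
$0.8k$ has probability at most $e^{-1.28k^2/n}$, which is small enough to
compensate.

\section{Pseudocalibration one pair at a time}\label{sec:construction}

Fix $p\in(0,1/2]$, a real number $k\in(0,n)$ and an integer $T\ge2$. Put
\[
\lambda=\frac kn,\qquad\kappa=\frac{k^2}{n}=\lambda^2n,\qquad
\ell=\ln\frac1{1-p}\le2p .
\]

\begin{definition}[The process]\label{def:process}
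Let $\pi_1,\pi_2,\dots$ be uniformly random two-element subsets of $[n]$, let
$s_1,s_2,\dots$ be uniformly random signs, and let $\tau$ be Poisson with mean
$2\ell\binom n2$, all independent. Define $m_t:2^{[n]}\to\mathbb R$ by
\[
m_0(S)=\begin{cases}\lambda^{|S|}&|S|\le T,\\0&|S|>T,\end{cases}
\qquad\qquad
m_t(S)=m_{t-1}(S)+s_t\,m_{t-1}(S\cup\pi_t).
\]
Let $\Lambda_t$ be the moment matrix of $m_t$. The output of the process is
$m=m_\tau$, its moment matrix $\Lambda=\Lambda_\tau$, and the graph $G$ with
edge set $\{\pi_t:t\le\tau,\ s_t=-1\}$. We also write
$K=\sum_v m(\{v\})$ for the unnormalized objective value.
\end{definition}

\begin{lemma}\label{lem:constraints}
The graph $G$ has distribution $G_{n,p}$. Moreover, $m_t(S)=0$ whenever
$|S|>T$, and $m(S)=0$ whenever $S$ contains an edge of $G$.
\end{lemma}

\begin{proof}
By Poisson splitting, the numbers of times that the various pairs are drawn
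with sign $-1$ are independent Poisson variables of mean $\ell$. So the pairs
are edges independently, each with probability $1-e^{-\ell}=p$.

If $m_{t-1}$ vanishes on a family of sets that is closed under taking
supersets, then so does $m_t$. This gives the second claim. It also gives the
third, because $s_t=-1$ implies $m_t(S)=0$ for all $S\supseteq\pi_t$.
\end{proof}

\begin{lemma}\label{lem:moments}
We have $\E[m(\emptyset)]=1$ and $\E[K]=k$. Furthermore,
\[
\Var[m(\emptyset)]\le\sigma^2\quad\text{and}\quad\Var[K]\le(k+T)^2\sigma^2,
\qquad\text{where }\ \sigma^2:=\sum_{j\ge2}\frac{(\kappa e^{\ell T})^j}{j!}.
\]
\end{lemma}

\begin{proof}
For $J\subseteq[\tau]$, let $s_J=\prod_{t\in J}s_t$ and
$\pi_J=\bigcup_{t\in J}\pi_t$. Unrolling the recursion gives
\[
m(S)=\sum_{J\subseteq[\tau]}s_J\,m_0(S\cup\pi_J).
\]
Given $\tau$ and the pairs, the $s_J$ are orthonormal and $s_\emptyset=1$. This
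gives the two means, and it shows that
$\Var[m(\emptyset)]=\E\sum_{J\ne\emptyset}m_0(\pi_J)^2$.

Fix a set $U$ of size $j$ with $2\le j\le T$. The number $X$ of steps
$t\le\tau$ with $\pi_t\subseteq U$ is Poisson with mean
$2\ell\binom j2\le\ell Tj$. At most $2^X$ sets $J$ have $\pi_J=U$, and
$\E[2^X]=e^{\E X}\le e^{\ell Tj}$. Hence
\[
\Var[m(\emptyset)]\le\sum_{j=2}^T\binom nj\lambda^{2j}e^{\ell Tj}\le\sigma^2 .
\]
The coefficient of $s_J$ in $K$ is $\sum_vm_0(\pi_J\cup\{v\})$, which lies
between $0$ and $(T+\lambda n)\,m_0(\pi_J)$. The bound on $\Var[K]$ follows.
\end{proof}

\begin{remark}
Averaging $m$ conditionally on $G$ replaces the factors $1\pm x_ux_v$ belonging
to a pair by $1-x_ux_v$ if the pair is an edge, and by $1+\frac p{1-p}x_ux_v$
if it is not. The result is the usual pseudocalibration for a planted
independent set, truncated to $T$ vertices. We will not use this.
\end{remark}

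\section{PSD-ness}\label{sec:psd}

\subsection{Statement of main lemmas}

The first lemma says that $\Lambda$ is nearly PSD. The second, which is
deterministic, says that this is enough.

\begin{lemma}[Distance to the PSD cone]\label{lem:distance}
\[
\E[\Phi(\Lambda)]\le e^{24\ell T^2}\sum_{j>T}\frac{(3\kappa)^j}{j!}.
\]
\end{lemma}

\begin{lemma}[Correction]\label{lem:correction}
Let $2\le D\le n$, and put
\[
R=(4en/D)^D,\qquad W=m(\emptyset)+R\sqrt{\Phi(\Lambda)}.
\]
For every outcome of the process, $W\ge0$ and $K\le\sos_D(G)\cdot W$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming
Lemmas~\ref{lem:distance} and~\ref{lem:correction}]
Run the process with
\[
p=\frac dn,\qquad T=\left\lfloor\frac n{100d}\right\rfloor,\qquad
\kappa=\frac T{40},\qquad k=\sqrt{\kappa n}.
\]
Then $\ell T\le1/50$. The hypothesis on $D$ implies $n/d\ge1/c$. By taking $c$
small, we may therefore assume that $T\ge n/(200d)$ and that $T$ exceeds any
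given absolute constant.

\emph{The correction is small.} We have
$\sum_{j>T}(3\kappa)^j/j!\le e^{-T}\sum_j(3e\kappa)^j/j!=e^{3e\kappa-T}$, so
Lemma~\ref{lem:distance} gives
\[
\E[\Phi(\Lambda)]\le\exp(0.48T+0.21T-T)\le e^{-T/4}.
\]
The function $D\mapsto D\ln(4en/D)$ is increasing on $(0,n]$. Hence, for small
$c$,
\[
\ln R\le\frac{cn}{d}\cdot\frac{\ln(4e/c)+\ln(d\ln d)}{\ln d}
\le\frac nd\cdot c\,\bigl(2\ln(4e/c)+2\bigr)\le\frac T{16}.
\]
Thus $R\sqrt{\Phi(\Lambda)}$ has $L^2$ norm at most $e^{-T/16}\le0.01$. By
Lemma~\ref{lem:moments},
$\E[m(\emptyset)^2]\le1+\sigma^2\le\exp(\kappa e^{1/50})\le e^{1.04\kappa}$.
Therefore
\begin{equation}\label{eq:W}
\E[W]\le1.01\qquad\text{and}\qquad\E[W^2]^{1/2}\le2e^{0.52\kappa}.
\end{equation}

\emph{The SoS value is large on average.} Let $Z=\sos_D(G)$ and $\mu=\E Z$, and
let $H=\max\{0,\,Z-\mu-0.8k\}$. By Lemma~\ref{lem:concentration},
\[
\E[H^2]\le\int_0^\infty2u\,e^{-2(0.8k+u)^2/n}\,du\le\frac n2\,e^{-1.28\kappa}.
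\]
Take expectations in Lemma~\ref{lem:correction}. Using $W\ge0$, Cauchy--Schwarz,
\eqref{eq:W} and $\sqrt n=k/\sqrt\kappa$, we get
\[
k=\E[K]\le\E[ZW]\le(\mu+0.8k)\,\E[W]+\E[HW]
\le1.01\mu+0.808k+k\sqrt{2/\kappa}\;e^{-0.12\kappa}.
\]
The last term is at most $0.05k$ because $\kappa$ is large. It follows that
$\mu\ge0.14k$.

\emph{The SoS value is large with high probability.} By
Lemma~\ref{lem:concentration} again, $\Pr[Z\le0.04k]\le e^{-\kappa/50}$. Since
$\kappa\ge n/(8000d)$ and $k\ge n/(90\sqrt d)$, the theorem follows for small
$c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jprtx}]
Take $c_0=2$ and let $D_*=\lfloor cn/(d\ln d)\rfloor$, which is at least $2$
for large $n$. Suppose that $D\le D_*$. Then $k\le cn/\sqrt d$ for large $n$.
With probability at least $1-e^{-c\sqrt n}$, Theorem~\ref{thm:main} provides a
feasible pseudoexpectation of degree $D_*$ and objective value at least $k$,
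and we restrict it to degree $D$. If instead $D>D_*$, then
$k\le d^{3/2}\ln^2d/(c^2n\log n)<1$ for large $n$, and evaluation at a
one-vertex independent set suffices.
\end{proof}

\subsection{Proof of main lemmas}

\subsubsection{Lemma~\ref{lem:distance}: distance to the PSD cone}

The following inequality is the heart of the proof. Its error term depends on
$A$ through $AM_-$, and does not involve the much larger matrix $M_+$.

\begin{lemma}[One step]\label{lem:step}
Let $M$ be a real symmetric matrix, and let $A$ be a real matrix such that
$A^2=A$ and $AM=MA^\top$. Then
\[
\frac{\Phi(M+AM)+\Phi(M-AM)}2\le\Phi(M)+\bigl(2+\op A^2\bigr)\fro{AM_-}^2 .
\]
\end{lemma}

\begin{proof}
Write $N=M_-$. Let $Q$ be the orthogonal projection onto the range of $N$, and
let $P=I-Q$. Then $MQ=-N$ and $PN=NP=0$.

Fix a sign $s$. Put $b=\sqrt{1+s}-1$ and $B=I+bA$, so that $|b|\le1$ and
$2b+b^2=s$. Since $AMA^\top=A^2M=AM$, we have
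\[
M+sAM=BMB^\top .
\]
We compare this with the PSD matrix $Y=PBM_+B^\top P$. The difference
$\Delta=M+sAM-Y$ is symmetric, and
\begin{align*}
\Delta Q&=(I+sA)MQ=-(N+sAN),\\
(Q\Delta P)^\top=P\Delta Q&=-s\,PAN,\\
P\Delta P&=-PBNB^\top P=-b^2\,PANA^\top P .
\end{align*}
By \eqref{eq:phi},
\begin{align*}
\Phi(M+sAM)\le\fro\Delta^2
&=\fro{\Delta Q}^2+\fro{Q\Delta P}^2+\fro{P\Delta P}^2\\
&\le\fro{N+sAN}^2+\bigl(1+\op A^2\bigr)\fro{AN}^2 .
\end{align*}
The average of $\fro{N+sAN}^2$ over the two signs is $\Phi(M)+\fro{AN}^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:distance}]
The matrix with entries $\lambda^{|S\cup S'|}$ is PSD, as it is the moment
matrix of a product distribution. It differs from $\Lambda_0$ only where
$|S\cup S'|>T$. A set of size $j$ equals $S\cup S'$ for exactly $3^j$ ordered
pairs $(S,S')$, so \eqref{eq:phi} gives
\begin{equation}\label{eq:start}
\Phi(\Lambda_0)\le\sum_{j>T}\binom nj3^j\lambda^{2j}
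\le\sum_{j>T}\frac{(3\kappa)^j}{j!}.
\end{equation}

For a pair $\pi$, let $A_\pi$ act on vectors $y$ indexed by subsets of $[n]$ by
$(A_\pi y)(S)=y(S\cup\pi)$. Then $A_\pi^2=A_\pi$. The matrix
$A_\pi\Lambda_{t-1}$ has entries $m_{t-1}(S\cup S'\cup\pi)$, so it is
symmetric, and
\[
\Lambda_t=\Lambda_{t-1}+s_tA_{\pi_t}\Lambda_{t-1}.
\]
Every $U\supseteq\pi$ equals $S\cup\pi$ for exactly four sets $S$. Hence
$\lVert A_\pi y\rVert^2=4\sum_{U\supseteq\pi}y(U)^2$, and in particular
$\op{A_\pi}^2\le4$. If $y$ is supported on sets of size at most $T$, then for a
uniformly random pair $\pi$,
\begin{equation}\label{eq:average}
\E_\pi\lVert A_\pi y\rVert^2
=4\sum_U\frac{\binom{|U|}2}{\binom n2}\,y(U)^2
\le\frac{4\binom T2}{\binom n2}\,\lVert y\rVert^2 .
\end{equation}
By Lemma~\ref{lem:constraints}, the columns of $\Lambda_{t-1}$ are supported on
such sets. So are the columns of its negative part, because they lie in its
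range.

Condition on the first $t-1$ steps. Average over $s_t$ using
Lemma~\ref{lem:step}, and then over $\pi_t$ by applying \eqref{eq:average} to
each column of $(\Lambda_{t-1})_-$. This gives
\[
\E[\Phi(\Lambda_t)]\le(1+\gamma)\,\E[\Phi(\Lambda_{t-1})],
\qquad\text{where }\ \gamma=24\binom T2\Big/\binom n2 .
\]
Finally, $\tau$ is Poisson and independent of the steps, so
\[
\E[\Phi(\Lambda)]\le\E\bigl[(1+\gamma)^\tau\bigr]\,\Phi(\Lambda_0)
=e^{2\ell\binom n2\gamma}\,\Phi(\Lambda_0)\le e^{24\ell T^2}\,\Phi(\Lambda_0).
\]
Together with \eqref{eq:start}, this proves the lemma.
\end{proof}

\subsubsection{Lemma~\ref{lem:correction}: correcting the solution}

\begin{proof}[Proof of Lemma~\ref{lem:correction}]
Let $\eta=\sqrt{\Phi(\Lambda)}$, and let $\mathcal I$ be the family of
independent sets of $G$ of size at most $D$. Let $L$ be the linear functional
that sends a monomial whose set of variables is $S$ to $m(S)$. Define also
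\[
L_0(f)=\sum_{S\in\mathcal I}2^{|S|}\sum_{X\subseteq S}f(\one_X),
\qquad\qquad L'=L+\eta L_0 .
\]
Both $L$ and $L_0$ vanish on the ideal generated by the constraint polynomials.
For $L$ this follows from Lemma~\ref{lem:constraints}, and for $L_0$ it holds
because every $X$ in the sum is independent.

We claim that $L'(f^2)\ge0$ whenever $\deg f\le D$. Reducing modulo the ideal,
we may assume that $f=\sum_{S\in\mathcal I}f_Sx^S$. Since
$\Lambda\succeq-\eta I$, we have $L(f^2)\ge-\eta\sum_Sf_S^2$. M\"obius
inversion gives $f_S=\sum_{X\subseteq S}(-1)^{|S\setminus X|}f(\one_X)$, so
$\sum_Sf_S^2\le L_0(f^2)$ by Cauchy--Schwarz. This proves the claim.

Next, $L_0(1)\le4^D\sum_{j\le D}\binom nj\le R$ and $L_0(x_v)\ge0$. Therefore
\[
0\le L'(1)\le W\qquad\text{and}\qquad K\le\sum_vL'(x_v).
\]
If $L'(1)>0$, then $L'/L'(1)$ is a feasible pseudoexpectation of degree $D$,
and hence $K\le\sos_D(G)\,L'(1)\le\sos_D(G)\,W$. If $L'(1)=0$, then
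$L'(x_v)=-L'((1-x_v)^2)\le0$ for every $v$, and hence $K\le0\le\sos_D(G)\,W$.
\end{proof}

\section{The dense regime}\label{sec:dense}

When $k^2/n$ is small, the total mass $m(\emptyset)$ is concentrated, and
Chebyshev's inequality takes the place of Lemma~\ref{lem:concentration}.

\begin{proposition}[cf.\ \cite{BHKKMP}]\label{prop:clique}
Fix $\eps\in(0,1/2)$ and let $D=\lfloor\eps^2\ln n/300\rfloor$. Then w.h.p.\
$G\sim G_{n,1/2}$ satisfies $\sos_D(G)>n^{1/2-\eps}$.
\end{proposition}

\begin{proof}
Assume that $n$ is large. Run the process with $p=1/2$, $k=2n^{1/2-\eps}$ and
$T=\lfloor\eps\ln n/(24\ell)\rfloor$. Then
\[
\kappa=4n^{-2\eps},\qquad e^{24\ell T}\le n^\eps,\qquad
\eps\ln n/17\le T\le k .
\]
By Lemma~\ref{lem:distance},
$\E[\Phi(\Lambda)]\le n^{\eps T}(3\kappa)^T\le n^{-\eps T/2}$. Since
$R^2\le n^{4D}\le n^{\eps T/4}$, we get $\E[R^2\Phi(\Lambda)]\le1/n$. In
Lemma~\ref{lem:moments} we have
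$\sigma^2\le(\kappa e^{\ell T})^2\le16n^{-2\eps}$. By the inequalities of Markov
and Chebyshev, with probability $1-O(n^{-2\eps})$ both $W\le1.2$ and $K>0.6k$.
Lemma~\ref{lem:correction} then gives $\sos_D(G)>k/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
If $d\le n^{1/(1+\eps_2)}$, apply Theorem~\ref{thm:main} with
$D=\lceil\ln n\rceil$. This suffices because $cn/\sqrt d\ge k$ for large $n$
and $n/d$ is at least a fixed power of $n$. Otherwise $k\le n^{1/2-\eps}$ with
$\eps=\eps_2/(2+2\eps_2)$. Couple $G_{n,d/n}$ as a subgraph of $G_{n,1/2}$.
Deleting edges only removes constraints, so Proposition~\ref{prop:clique}
applies. In both cases a sufficiently small $\delta=\delta(\eps_2)$ works.
\end{proof}

\section{Open Problems}

We have not tried to optimize $c$. Does $\sos_D(G)$ agree with $\vartheta(G)$
up to a factor $1+o(1)$ when $D$ is constant and $d$ is large? It would also be
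interesting to close the gap of $\ln^2d$ between the degree in
Theorem~\ref{thm:main} and the degree at which the hierarchy becomes exact.

As in \cite{JPRTX}, our pseudoexpectation has large objective value but does
not satisfy $\sum_vx_v=k$ as a polynomial constraint. Our argument also uses
the independence of the edges, so it does not apply as it stands to random
regular graphs.

Lemma~\ref{lem:step} makes no reference to graphs. It may be useful for other
problems in which a random input reweights the solutions by a product of
independent factors, such as coloring and densest subgraph.

\begin{thebibliography}{99}

\bibitem{BHKKMP}
B.~Barak, S.~B. Hopkins, J.~Kelner, P.~K. Kothari, A.~Moitra and A.~Potechin.
A nearly tight sum-of-squares lower bound for the planted clique problem.
\emph{SIAM J. Comput.} 48(2):687--735, 2019.

\bibitem{CO05}
A.~Coja-Oghlan. The Lov\'asz number of random graphs.
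\emph{Combin. Probab. Comput.} 14(4):439--465, 2005.

\bibitem{Eldan13}
R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic
localization scheme. \emph{Geom. Funct. Anal.} 23(2):532--569, 2013.

\bibitem{Frieze90}
A.~M. Frieze. On the independence number of random graphs.
\emph{Discrete Math.} 81(2):171--175, 1990.

\bibitem{HKPRSS17}
S.~B. Hopkins, P.~K. Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and
D.~Steurer. The power of sum-of-squares for detecting hidden structures.
\emph{FOCS}, 2017.

\bibitem{JPRTX}
C.~Jones, A.~Potechin, G.~Rajendran, M.~Tulsiani and J.~Xu.
Sum-of-squares lower bounds for sparse independent set.
\emph{FOCS}, 2021. arXiv:2111.09250.

\bibitem{KPX24}
P.~K. Kothari, A.~Potechin and J.~Xu. Sum-of-squares lower bounds for
independent set in ultra-sparse random graphs.
\emph{STOC}, 2024. arXiv:2406.18429.

\bibitem{Laurent03}
M.~Laurent. A comparison of the Sherali--Adams, Lov\'asz--Schrijver, and
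Lasserre relaxations for 0--1 programming.
\emph{Math. Oper. Res.} 28(3):470--496, 2003.

\bibitem{McD89}
C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in
Combinatorics}, pages 148--188. Cambridge University Press, 1989.

\bibitem{Pang21}
S.~Pang. SOS lower bound for exact planted clique.
\emph{CCC}, 2021. ECCC TR21-070.

\bibitem{PR20}
A.~Potechin and G.~Rajendran. Machinery for proving sum-of-squares lower bounds
on certification problems. arXiv:2011.04253, 2020.

\bibitem{PX26}
A.~Potechin and J.~Xu. Sharp Lov\'asz-theta bounds on random graphs.
arXiv:2609.30064, 2026.

\bibitem{RS09}
P.~Raghavendra and D.~Steurer. How to round any CSP. \emph{FOCS}, 2009.

\bibitem{SS87}
E.~Shamir and J.~Spencer. Sharp concentration of the chromatic number on random
graphs $G_{n,p}$. \emph{Combinatorica} 7(1):121--129, 1987.

\end{thebibliography}

\end{document}
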